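\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Area}{Area}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}

\title{The Willmore conjecture for immersed tori in Riemannian manifolds of bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a sharp Willmore inequality for tori in Riemannian manifolds of arbitrary dimension and topology. First, if $(M,h)$ is complete with sectional curvature $K^M\le 1$ and injectivity radius at least $\pi$, then every immersed torus satisfies $\int(\frac14|H|^2+1)\ge 2\pi^2$. In each such manifold $2\pi^2$ is the infimum. After rescaling, the result applies to every manifold of bounded geometry, and in particular to every closed manifold. Second, a minimal torus in $M$ has area at least $2\pi^2$, with equality exactly for the Clifford torus of a totally geodesic unit $3$-sphere. This covers all simply connected quarter-pinched manifolds. The conformal group is replaced by a curve in the hyperbolic cone over $M$, chosen by a convex variational problem.
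\end{abstract}

\centerline{\bf AMS subject classification:}
\centerline{53C21, 53C23, 53C24, 53C42, 58E99}

\section{Introduction}

The papers \cite{KMS} of Kuwert, Mondino and Schygulla and \cite{MS} of Mondino and Schygulla ask which parts of the euclidean theory of the Willmore functional survive in a manifold of variable curvature, under global hypotheses on the metric. They carried Simon's existence theory \cite{SiL} over to spheres in $3$-manifolds. Here we take up the best known problem of the euclidean theory, Willmore's conjecture on tori.

We study two questions: the least energy of an immersed torus, and the least area of a minimal torus. In both, $(M,h)$ is a complete connected Riemannian manifold without boundary, of dimension $n\ge3$, such that
\begin{itemize}
\item[$i)$] the sectional curvature satisfies $K^M\le 1$,
\item[$ii)$] the injectivity radius satisfies $Inj(M,h)\ge\pi$.
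\end{itemize}
For an immersed closed surface $f:\Sigma\to M$ with induced metric $g=f^*h$ and mean curvature vector $H$ (the trace of the second fundamental form), we consider the functional of \cite{KMS,MS}
\[
W_1(f)=\int_\Sigma\Big(\frac{|H|^2}{4}+1\Big)\,d\mu_g .
\]
In the unit sphere this is the conformally invariant Willmore energy. It takes the value $2\pi^2$ on the Clifford torus $\Sp^1(1/\sqrt2)\times\Sp^1(1/\sqrt2)\subset\Sp^3$.

\begin{thm}\label{thm:main}
Let $(M,h)$ satisfy $i)$ and $ii)$. Then every smooth immersion $f:T^2\to M$ of a torus satisfies
\[
W_1(f)\ge 2\pi^2 .
\]
Moreover, $2\pi^2$ is the infimum of $W_1$ over immersed tori in $M$.
\end{thm}

The numbers $1$ and $\pi$ are only a normalization. If $K^M\le\Lambda$ and $Inj(M,h)\ge\bar\rho>0$, as in \cite{MS}, then rescaling the metric gives
\begin{equation}\label{eq:scaled}
\int_{T^2}\Big(\frac{|H|^2}{4}+\kappa\Big)\,d\mu_g\ge 2\pi^2,\qquad \kappa=\max\{\Lambda,\pi^2/\bar\rho^{\,2}\}.
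\end{equation}

For the round $\Sp^3$, Theorem \ref{thm:main} is due to Marques and Neves \cite{MN}, who treat every positive genus. For the round $\Sp^n$ it was proved very recently by Ni and Wang \cite{NW}. Certain conformal classes of tori had been settled by Li and Yau \cite{LY} and by Montiel and Ros \cite{MoR}. Under an upper bound on a variable curvature, the lower bounds known to us come from monotonicity formulas; they detect multiple points but not the genus, see \cite{Sch,LeF}. Willmore tori of small area were constructed in \cite{IMM} by perturbation methods.

The closest work is \cite{NW}, and from it we take the idea of averaging along the shortest closed geodesics of the uniformizing flat metric. Ni and Wang balance the torus once by a M\"obius transformation. They then study the euclidean means of these circles through the Gauss map, Fourier analysis and Fenchel's inequality, in three ranges of moduli. None of this is available in a general $M$. Since the curvature may be positive, even the centre of mass used by Li and Yau need not exist; for this reason Heintze's eigenvalue bound \cite{Hei} assumes that the surface lies in a ball of radius $\pi/4$. We make no assumption on the size, position or homotopy class of the torus. In the round sphere our argument is a new and shorter proof of the theorem of \cite{NW}.

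To describe the equality case, let $\Sp_p$ be the unit sphere of $\R\oplus T_pM$. Define $\Phi_p:M\to\Sp_p$ by $\Phi_p(\exp_p r\vartheta)=(\cos r,\sin r\,\vartheta)$ for $|\vartheta|=1$ and $0\le r<\pi$, and by $\Phi_p=(-1,0)$ elsewhere.

\begin{thm}\label{thm:eq}
Let $(M,h)$ satisfy $i)$ and $ii)$, and let $f:T^2\to M$ be an immersion with $W_1(f)=2\pi^2$. Then there is $p\in M$ such that $\Phi_p\circ f$ is an isometric embedding of $(T^2,f^*h)$ onto a M\"obius image of the Clifford torus. If $K^M<1$ everywhere, no such $f$ exists.
\end{thm}

For minimal tori, equality determines the ambient geometry as well.

\begin{thm}\label{thm:min}
Let $(M,h)$ satisfy $i)$ and $ii)$. Then every immersed minimal torus in $M$ has area at least $2\pi^2$. Equality holds if and only if it is the Clifford torus of an embedded, totally geodesic, round $3$-sphere of radius $1$ in $M$. If equality holds and $n=3$, then $M$ is the unit sphere.
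\end{thm}

This is a counterpart for tori of the rigidity theorem of Mazet and Rosenberg \cite{MaR} on minimal spheres of area $4\pi$. For spheres in dimension three the area bound follows at once from the Gauss--Bonnet theorem. For tori that theorem gives no lower bound.

\begin{rem}
The hypotheses cannot be omitted. In the round $\Sp^3$ of radius $r<1$ the Clifford torus has $W_1=2\pi^2r^2$. In $\R P^3$ with $K^M=1$, where only $ii)$ fails, its quotient has $W_1=\pi^2$. When $n=3$, condition $i)$ forces the scalar curvature to be at most $6$, whereas \cite{MS} minimizes $W_1$ among spheres when it exceeds $6$ somewhere. Our method does not treat surfaces of genus at least two.
\end{rem}

We comment on the range of the assumptions. Condition $ii)$ holds automatically if $M$ is simply connected with $\frac14\le K^M\le1$ \cite{KlS}. It also holds if $M$ is closed, simply connected and even-dimensional with $0<K^M\le 1$ \cite[Chapter 5]{CE}. Minimal tori exist, for instance, in every $3$-sphere of positive Ricci curvature \cite{Wh}. Now let $M$ be any closed manifold with $K^M\le\Lambda$, $\Lambda>0$, and let $\ell$ be the length of its shortest closed geodesic. Klingenberg's lemma $Inj\ge\min\{\pi/\sqrt\Lambda,\ell/2\}$ and \eqref{eq:scaled} show that every minimal torus, null-homotopic or not, satisfies
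\[
\Area\ge\min\{2\pi^2/\Lambda,\ \ell^2/2\}.
\]

We end with a description of the proofs. For the round sphere, M\"obius gauges are parametrized by hyperbolic space. For general $M$ we use the hyperbolic cone over $M$, a CAT($-1$) space that is singular at its vertex, and we call its points centres. A fixed centre gives only a conformal area, which is too small on long tori.

In Section 2 we prove Theorem \ref{thm:main}. We let the centre move along the torus, choose its path by minimizing a convex functional, and combine three estimates for the minimizer. For the remaining conformal classes a fixed centre suffices, but it may be the vertex, where the torus cannot be balanced. We then show that the defect of balancing is a second order loss in one Poincar\'e inequality and a first order gain in another. In Section 3 we prove Theorems \ref{thm:eq} and \ref{thm:min}.

\section{Proof of Theorem \ref{thm:main}}

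\subsection{Geometric estimates and a first variation formula with moving centre}

The letter $d$ denotes the distance in whichever space is under discussion, and $\av$ denotes a mean value. On $M\times M$ we set
\[
\delta=\min\{d,\pi\},\qquad \chi=\cos\delta .
\]

\begin{lem}\label{lem:chi}
The function $\chi(p,q)$ is $C^1$ with locally Lipschitz differential. It is smooth on $\{d<\pi\}$, and there $\nabla^2_q\chi\le-\chi\,h$. Moreover $\Phi_p(q)=(\chi,\nabla_p\chi)$, and $\Phi_p$ is $1$-Lipschitz from $(M,\delta)$ to $\Sp_p$.
\end{lem}

\begin{proof}
Smoothness on $\{d<\pi\}$ and the formula for $\Phi_p$ follow from $ii)$. On this set, $i)$ and the Hessian and Rauch comparison theorems give $\nabla_q^2\chi\le-\chi h$ and $|d\Phi_p|\le1$. The map $\Phi_p$ is continuous, is constant on $\{d\ge\pi\}$, and has a target of diameter $\pi$. Hence it is $1$-Lipschitz for $\delta$.

The second derivatives of $\chi$ are locally bounded up to the boundary of $\{d<\pi\}$. For the mixed ones this is the bound on $d\Phi_p$. For the pure ones it is Hessian comparison, using $i)$ and a lower curvature bound on a compact set. Since $d\chi\to0$ as $d\to\pi$, the first assertion follows.
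\end{proof}

We recall some standard facts about a complete CAT(0) space $Y$; see \cite{BH,St}. For a geodesic $\gamma:[0,1]\to Y$ and $P\in Y$,
\begin{equation}\label{eq:CN}
d^2(P,\gamma_s)\le(1-s)d^2(P,\gamma_0)+s\,d^2(P,\gamma_1)-s(1-s)d^2(\gamma_0,\gamma_1).
\end{equation}
For any four points,
\begin{equation}\label{eq:quad}
d^2(P_1,P_3)+d^2(P_2,P_4)\le d^2(P_1,P_2)+d^2(P_2,P_3)+d^2(P_3,P_4)+d^2(P_4,P_1).
\end{equation}
A compactly supported probability measure $\nu$ has a barycentre $O$, and
\begin{equation}\label{eq:var}
2\int d^2(O,P)\,d\nu(P)\le\iint d^2(P,P')\,d\nu(P)\,d\nu(P').
\end{equation}
The next lemma is a form of Gromov's Wirtinger inequality \cite{Gro}.

\begin{lem}\label{lem:wirt}
Let $\gamma:\R/2\pi b\Z\to Y$ be Lipschitz. Then
\[
\av_{s,s'}d^2(\gamma(s),\gamma(s'))\le 2b^2\av|\gamma'|^2 .
\]
The inequality is strict if $Y$ is CAT($-1$) and $\gamma$ has constant positive speed.
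\end{lem}

\begin{proof}
By Reshetnyak's majorization theorem \cite{Res}, there is a closed plane curve $\bar\gamma$ with $|\bar\gamma'|=|\gamma'|$ and $d(\gamma(s),\gamma(s'))\le|\bar\gamma(s)-\bar\gamma(s')|$. The classical Wirtinger inequality for $\bar\gamma$ gives the claim.

If equality holds and the speed is a positive constant, then $\bar\gamma$ is a round circle of some radius $R$, and corresponding chords agree. So four points of $\gamma$ have the mutual distances of a euclidean square with diagonals $2R$. Let $m$ be the midpoint of one diagonal. In a CAT($-1$) space each of the other two points $P$ satisfies $\cosh d(P,m)\le\cosh(\sqrt2R)/\cosh R<\cosh R$. Thus the other diagonal is shorter than $2R$, a contradiction.
\end{proof}

By $i)$ and $ii)$, $M$ is a CAT(1) space \cite[II.1A.6, II.4.9]{BH}. Collapse $\{0\}\times M$ in $[0,\infty)\times M$ to a vertex $o$. On the resulting set, define the euclidean cone $Y_0$ and the hyperbolic cone $X$ by
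\begin{align*}
d_{Y_0}^2\big((t,p),(t',p')\big)&=t^2+t'^2-2tt'\chi(p,p'),\\
\cosh d_X\big((t,p),(t',p')\big)&=\cosh t\cosh t'-\sinh t\sinh t'\,\chi(p,p').
\end{align*}
Both are complete. By Berestovskii's theorem \cite[II.3.14]{BH}, $Y_0$ is CAT(0) and $X$ is CAT($-1$). Away from $o$, the space $X$ is the Riemannian manifold with metric $dt^2+\sinh^2t\;h$. We identify $T_{(t,p)}X$ isometrically with $\R\oplus T_pM$ in the natural way.

For $q\in M$ and $Z=(t,p)\in X$ we put
\[
\phi(q,Z)=\cosh t-\sinh t\,\chi(p,q),\qquad\psi=\log\phi,\qquad V=\nabla_q\psi=-\frac{\sinh t}{\phi}\nabla_q\chi .
\]
Then $\psi(q,\cdot)=\lim_{s\to\infty}[d_X(\cdot,(s,q))-s]$ is a Busemann function. So it is convex and $1$-Lipschitz on $X$, and it vanishes at $o$. By Lemma \ref{lem:chi} and the factor $\sinh t$, the field $V$ is Lipschitz in $(q,Z)$ on bounded sets, including at the vertex.

For $t>0$ we also set $F=-\nabla_Z\psi$. Direct computation gives
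\begin{equation}\label{eq:F}
F=\mu_t(\Phi_p(q)),\qquad \mu_t(\xi_0,\xi')=\frac{(\xi_0\cosh t-\sinh t,\ \xi')}{\cosh t-\xi_0\sinh t}.
\end{equation}
Here $\mu_t$ is a M\"obius transformation of $\Sp_p$, and its conformal factor at $\Phi_p(q)$ is $1/\phi$. Therefore
\begin{equation}\label{eq:dF}
|F|=1,\qquad |d_qF|\le 1/\phi .
\end{equation}

Where $d(p,q)\ge\pi$ we have $\psi=t$, $F=-\partial_t$ and $V=0$. At such points, derivatives of $\psi$, $F$ and $V$ will mean derivatives of these expressions. Two Lipschitz maps have the same derivative almost everywhere on the set where they coincide. So with this convention the chain rule holds almost everywhere in all computations below.

\begin{lem}\label{lem:hess}
For $t>0$ and $\zeta\in T_ZX$,
\begin{equation}\label{eq:hessZ}
\nabla_Z^2\psi(\zeta,\zeta)\ge|\zeta|^2-\langle F,\zeta\rangle^2 .
\end{equation}
For $t\ge0$ and every $2$-plane $\Pi\subset T_qM$, let $V^\perp$ be the component of $V$ normal to $\Pi$. Then
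\begin{equation}\label{eq:hessq}
1+\tr_\Pi\nabla^2_q\psi-|V^\perp|^2\ge\phi^{-2}.
\end{equation}
\end{lem}

\begin{proof}
If $d(p,q)\ge\pi$, the two claims follow from $\nabla^2t=\coth t\,(\langle\cdot,\cdot\rangle-dt^2)$ and $1\ge e^{-2t}$. So let $d(p,q)<\pi$.

Along a unit speed geodesic of a CAT($-1$) space, the function $w=\cosh d(\cdot,P)$ satisfies $w(s+r)+w(s-r)\ge2w(s)\cosh r$. The same inequality holds for the limit $\phi(q,\cdot)=\lim_{s\to\infty}2e^{-s}\cosh d_X(\cdot,(s,q))$. Hence $\nabla^2_Z\phi\ge\phi\,\langle\cdot,\cdot\rangle$, which is \eqref{eq:hessZ}.

By Lemma \ref{lem:chi}, $\nabla_q^2\psi\ge\phi^{-1}\chi\sinh t\;h-V\otimes V$. Also $|V|^2=\phi^{-2}(1-\chi^2)\sinh^2t$. So the left side of \eqref{eq:hessq} is at least
\[
1+\frac{2\chi\sinh t}{\phi}-|V|^2=\frac{(\phi+\chi\sinh t)^2-\sinh^2t}{\phi^2}=\frac1{\phi^2}.\qedhere
\]
\end{proof}

Now fix an immersed torus. By uniformization we may assume that $f$ is defined on
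\[
T=\R^2\big/2\pi\big(\Z(1,0)+\Z(a,b)\big),\qquad 0\le a\le\tfrac12,\quad b>0,\quad a^2+b^2\ge1,
\]
and that $f^*h=e^{2u}(dx^2+dy^2)$. The flat area of $T$ is $4\pi^2b$. We write $\av$ for the mean over $T$ with respect to $dx\,dy$, and $\av_x$ for the mean over $x\in[0,2\pi]$ at fixed $y$.

Given a Lipschitz curve $Z=(t,p):\R/2\pi b\Z\to X$, we evaluate $\phi$, $\psi$, $V$ and $F$ at $(f(x,y),Z(y))$. We set
\[
I=\{y:Z(y)\ne o\},\qquad \rho=e^u/\phi,\qquad F_2=d_qF(f_y)\in T_{Z(y)}X .
\]
Let $Z'^\perp$ be the component of $Z'$ orthogonal to $F$. For $y\notin I$ we put $F_2=Z'=Z'^\perp=0$; the metric speed of $Z$ does vanish almost everywhere off $I$. By \eqref{eq:dF},
\begin{equation}\label{eq:F2}
|F_2|\le\rho,\qquad\langle F_2,Z'\rangle=\langle F_2,Z'^\perp\rangle .
\end{equation}

\begin{pro}\label{pro:fv}
For every such curve $Z$,
\[
W_1(f)\ge4\pi^2b\,\av\big(\rho^2-\langle F_2,Z'\rangle\big).
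\]
If equality holds, then $H=-2V^\perp$.
\end{pro}

\begin{proof}
The field $V$ is Lipschitz along $f$. It vanishes for $y\notin I$, so its derivatives vanish almost everywhere there. For $y\in I$, the mixed derivative of $\psi$ in the directions $f_y$ and $Z'$ equals $-\langle F_2,Z'\rangle$. Hence almost everywhere on $T$
\[
\langle\nabla_xV,f_x\rangle+\langle\nabla_yV,f_y\rangle=e^{2u}\tr_{\Pi}\nabla_q^2\psi-\langle F_2,Z'\rangle,
\]
where $\Pi$ is the tangent plane of $f$. Since $\nabla_xf_x+\nabla_yf_y=e^{2u}H$, the integral of the left side over $T$ is
\[
-\int\langle H,V\rangle\,d\mu_g=\int\Big(\frac{|H|^2}4+|V^\perp|^2-\Big|\frac H2+V^\perp\Big|^2\Big)d\mu_g .
\]
Both assertions now follow from \eqref{eq:hessq}.
\end{proof}

\subsection{Existence and a priori estimates for a minimizing curve of centres}

The function
\[
\beta(y,Z)=\av_x\psi(f(x,y),Z)
\]
is $2\pi b$-periodic in $y$, and is convex and $1$-Lipschitz in $Z$. Its derivative $\beta_y=\av_x\langle V,f_y\rangle$ is Lipschitz in $(y,Z)$ on bounded sets. Minimizing $\beta(y,\cdot)$ for each $y$ would give the analogue of the conformal barycentre \cite{DE} of the circle $f(\cdot,y)$. We penalize the motion of this point instead. For $\lambda>0$ and closed curves $Z:\R/2\pi b\Z\to X$, consider
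\[
\cF(Z)=\int_0^{2\pi b}\Big(\frac\lambda2|Z'|^2+\beta(y,Z(y))\Big)dy .
\]

Since $f$ is an immersion, each point has finitely many preimages. By compactness there is $r>0$ such that, for all $p$ and $y$, the set $\{x\in[0,2\pi]:d(p,f(x,y))<r\}$ has measure at most $\pi/2$. We use $\psi\ge-t$ on this set and $\psi\ge t+\log\frac{1-\chi}2$ on its complement. This gives
\begin{equation}\label{eq:coer}
\beta(y,(t,p))\ge t/2-C .
\end{equation}

\begin{lem}\label{lem:min}
The functional $\cF$ has a minimizer $Z$, and $Z$ is Lipschitz. Put $c(y)=\av_xF$ for $y\in I$, and $c(y)=0$ otherwise. Then the following hold.
\begin{itemize}
\item[i)] On an interval of length $L\le2\pi b$, let $\gamma$ be the constant speed geodesic with the same endpoints as $Z$. Then $d(Z,\gamma)\le L^2/(2\lambda)$ on that interval.
\item[ii)] On $I$ the curve $Z$ is $C^2$, and $\lambda\nabla_yZ'=-c$.
\item[iii)] For almost every $y\notin I$, we have $\av_x\chi(q,f(x,y))\le0$ for all $q\in M$.
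\end{itemize}
\end{lem}

\begin{proof}
The space $L^2(\R/2\pi b\Z,X)$ is complete and CAT(0), and $\cF$ is convex and lower semicontinuous on it \cite{KSch}. Its sublevel sets are bounded by \eqref{eq:coer}. Such a functional attains its minimum \cite[Section 2.2]{Bac}.

To prove i), let $[y_-,y_+]$ be the interval and let $m$ be the maximum of $d(Z,\gamma)$ on it. We may assume $m>0$. Say it is attained at $y=y_-+sL$. By the Cauchy--Schwarz inequality and \eqref{eq:CN},
\[
\int_{y_-}^{y_+}|Z'|^2\ge\frac{d^2(Z(y_-),Z(y))}{sL}+\frac{d^2(Z(y),Z(y_+))}{(1-s)L}\ge\int_{y_-}^{y_+}|\gamma'|^2+\frac{4m^2}L .
\]
Replacing $Z$ by $\gamma$ changes $\int\beta$ by at most $Lm$. Minimality gives $2\lambda m^2/L\le Lm$, which is i).

In particular, $\ell(r)=d(Z(y),Z(y+r))/r$ satisfies $\ell(r)\le\ell(2r)+2r/\lambda$ for $0<r\le\pi b$. Iterating this inequality shows that $Z$ is Lipschitz.

Statement ii) is the Euler--Lagrange equation in the Riemannian manifold $X\setminus\{o\}$, where $\nabla_Z\beta=-\av_xF$ is locally Lipschitz.

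For iii), let $y_0$ be a density point of the complement of $I$. Suppose that $\eta=\av_x\chi(q,f(x,y_0))>0$ for some $q$. Choose $y_\pm\notin I$ with $y_-<y_0<y_+$ and $L=y_+-y_-\to0$. By density, the components of $I$ in $[y_-,y_+]$ have length $o(L)$. So i) gives $t=o(L^2)$ on $[y_-,y_+]$, and this interval contributes at least $-o(L^3)$ to $\cF(Z)$.

On the same interval consider the competitor
\[
y\mapsto(\tau(y),q),\qquad\tau(y)=\frac\eta{2\lambda}(y-y_-)(y_+-y).
\]
We have $\beta(y,(\tau,q))=-\eta\tau+o(L^2)$, so the competitor contributes
\[
\int_{y_-}^{y_+}\Big(\frac\lambda2\tau'^2-\eta\tau\Big)dy+o(L^3)=-\frac{\eta^2L^3}{24\lambda}+o(L^3).
\]
This contradicts minimality.
\end{proof}

For this minimizer we define
\[
\cE=\av\rho^2,\quad \cS=\av\langle F_2,Z'\rangle,\quad \cQ=\av|Z'^\perp|^2,\quad \cP=\av|Z'|^2,\quad \cA=\lambda^{-2}\av|c|^2 .
\]

\begin{pro}\label{pro:three}
The following estimates hold:
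\begin{align}
\cE&\ge1-\lambda^2\cA,\label{eq:one}\\
\cS&\ge\lambda\cA+\cQ,\label{eq:two}\\
\cQ&\le\cP\le b^2\cA.\label{eq:three}
\end{align}
If $Z$ has constant positive speed, then $\cP<b^2\cA$.
\end{pro}

\begin{proof}
For $y\in I$, the map $x\mapsto F$ is a closed curve of unit vectors in $T_{Z(y)}X$. Its mean is $c(y)$ and its speed is at most $\rho$. Wirtinger's inequality gives $\av_x\rho^2\ge1-|c|^2$.

For $y\notin I$ we have $\rho=|f_x|$. We apply Lemma \ref{lem:wirt} to the curve $x\mapsto(1,f(x,y))$ in $Y_0$, and use Lemma \ref{lem:min} iii). For almost every such $y$ this gives
\[
2\av_x\rho^2\ge\av_{x,x'}\big(2-2\chi(f(x,y),f(x',y))\big)\ge2 .
\]
This proves \eqref{eq:one}.

To control the passages of $Z$ through the vertex we use the following observation. Let $w$ be continuous and periodic, and suppose that
\begin{equation}\label{eq:semi}
w(y+r)+w(y-r)-2w(y)\ge-Cr^2\quad\text{for all $y$ and all small $r$}.
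\end{equation}
Then $w+Cy^2/2$ is convex. So $w$ has a second derivative $w''$ almost everywhere, and the singular part of its distributional second derivative is nonnegative. Therefore $\av w''\le0$. Moreover, $w''=0$ almost everywhere on any level set of $w$.

By Lemma \ref{lem:min} i), the midpoint of $Z(y-r)$ and $Z(y+r)$ lies within $2r^2/\lambda$ of $Z(y)$. Hence \eqref{eq:semi} holds for $w=U\circ Z$ whenever $U$ is convex on $X$ and Lipschitz on bounded sets. It also holds for $w(y)=\beta(y,Z(y))$. Indeed, $\beta_y$ and $Z$ are Lipschitz, so
\[
w(y\pm r)=\beta(y,Z(y\pm r))\pm r\,j(y)+O(r^2),\qquad j(y)=\beta_y(y,Z(y)),
\]
and $\beta(y,\cdot)$ is convex and $1$-Lipschitz.

We apply the observation to this $w$. The function $j$ is Lipschitz and periodic. Off $I$ we have $w=j=0$, so $w''=j'=0$ almost everywhere there. On $I$ we have $w'=j-\langle c,Z'\rangle$, and almost everywhere
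\[
\langle\nabla_yc,Z'\rangle=\av_x\big(\langle F_2,Z'\rangle-\nabla^2_Z\psi(Z',Z')\big).
\]
By Lemma \ref{lem:min} ii) and \eqref{eq:hessZ}, it follows that almost everywhere
\[
w''\ge j'-\av_x\langle F_2,Z'\rangle+\av_x|Z'^\perp|^2+|c|^2/\lambda .
\]
Taking the mean gives \eqref{eq:two}.

Finally, let $O$ be the barycentre of the curve $Z$ with respect to $dy$, and take $w=\frac12d^2(O,Z)$. At a point $y\in I$, the midpoint of $Z(y\pm r)$ has distance $\frac12r^2|\nabla_yZ'|+o(r^2)$ from $Z(y)$. So \eqref{eq:CN} with $s=\frac12$ gives
\[
w''\ge|Z'|^2-d(O,Z)\,|c|/\lambda
\]
almost everywhere on $I$. Off $I$ both sides vanish almost everywhere. We take the mean and use the Cauchy--Schwarz inequality, \eqref{eq:var} and Lemma \ref{lem:wirt}:
\[
\cP^2\le\cA\,\av d^2(O,Z)\le b^2\cA\,\cP .
\]
This proves \eqref{eq:three}, since $\cQ\le\cP$ by definition. The last assertion follows from the strict case of Lemma \ref{lem:wirt}.
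\end{proof}

\subsection{The lower bound for conformal classes with $b>1$}

\begin{pro}\label{pro:long}
If $b>1$, then $W_1(f)>2\pi^2$.
\end{pro}

\begin{proof}
Put $\sigma=b/(b-1)$, and let $Z$ minimize $\cF$ with $\lambda=b\sigma$. By \eqref{eq:F2},
\begin{equation}\label{eq:cs}
\rho^2\ge|F_2|^2\ge2\sigma\langle F_2,Z'\rangle-\sigma^2|Z'^\perp|^2 ,
\end{equation}
so $\cE\ge2\sigma\cS-\sigma^2\cQ$. We use Proposition \ref{pro:fv}, then this estimate together with \eqref{eq:one}, and then \eqref{eq:two}. Since $b=\sigma(b-1)$, we obtain
\begin{align*}
\frac{W_1(f)}{2\pi^2}&\ge \cE+(2b-1)\cE-2b\cS\\
&\ge1-b^2\sigma^2\cA+2b\sigma\,\cS-(2b-1)\sigma^2\cQ\\
&\ge1+b^2\sigma^2\cA+\big(2b\sigma-(2b-1)\sigma^2\big)\cQ\\
&=1+\sigma^2\big(b^2\cA-\cQ\big).
\end{align*}
By \eqref{eq:three}, the right side is at least $1$.

Suppose that $W_1(f)=2\pi^2$. Then $\cQ=\cP=b^2\cA$, and equality holds almost everywhere in \eqref{eq:cs}. Thus $\langle F,Z'\rangle=0$ and $\rho=\sigma|Z'|$ almost everywhere. Since $\rho>0$, the set $I$ has full measure. On $I$ we have $\langle c,Z'\rangle=0$, so $|Z'|$ is locally constant there by Lemma \ref{lem:min} ii). The Lipschitz function $\rho$ therefore has zero derivative almost everywhere. So $Z$ has constant positive speed, and Proposition \ref{pro:three} gives $\cP<b^2\cA$, a contradiction.
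\end{proof}

\subsection{The lower bound for conformal classes with $b\le1$}

Here the centre is fixed. We use the lattice directions $v_1=(1,0)$, $v_2=(a,b)$ and $v_3=v_2-v_1$. The first lemma is a Poincar\'e inequality that needs no balancing.

\begin{lem}\label{lem:prod}
With $z,z'$ ranging over $T$,
\[
\av_{z,z'}\big(1-\chi(f(z),f(z'))\big)\le(1+a^2+b^2)\av e^{2u}.
\]
\end{lem}

\begin{proof}
Regard $f$ as a map into $\{1\}\times M\subset Y_0$. For $v\in T$ put
\[
D(v)=\av_z d^2_{Y_0}(f(z),f(z+v))=\av_z\big(2-2\chi(f(z),f(z+v))\big).
\]
Apply \eqref{eq:quad} to the images of $z$, $z+v$, $z+v+v'$, $z+v'$, and average in $z$. This gives
\[
D(v+v')+D(v-v')\le2D(v)+2D(v').
\]
Take $v=sv_1$ and $v'=s'v_2$, and average over $s,s'\in[0,2\pi]$. Both $v+v'$ and $v-v'$ are uniformly distributed on $T$, so
\[
\av D\le\av_sD(sv_1)+\av_sD(sv_2).
\]
Now apply Lemma \ref{lem:wirt} to the closed curves $s\mapsto f(z+sv_i)$ and average in $z$. We get $\av_sD(sv_i)\le2|v_i|^2\av e^{2u}$, and the lemma follows.
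\end{proof}

\begin{pro}\label{pro:short}
If $b\le1$, then $W_1(f)\ge2\pi^2$. If equality holds, then $(a,b)=(0,1)$. In that case there are $t\ge0$ and $p\in M$ such that $G=\mu_t\circ\Phi_p\circ f$ has mean zero and, for the constant centre $(t,p)$,
\[
\av\rho^2=\tfrac12,\qquad H=-2V^\perp .
\]
\end{pro}

\begin{proof}
Consider the function $B(Z)=\av\psi(f,Z)$ on $X$. It satisfies $B(o)=0$ and $B\ge t/2-C$. It equals $t$ when $p$ has distance at least $\pi$ from $f(T)$. So $B$ attains its minimum. We choose $(t,p)$ as follows, and put $G=\mu_t\circ\Phi_p\circ f$ and $\epsilon=|\av G|$.

If the minimum is attained away from the vertex, let $(t,p)$ be a minimum point. Then $\epsilon=0$ by \eqref{eq:F}. This is the balancing of Hersch, Li and Yau \cite{LY}.

Otherwise $o$ is the minimum point. Differentiating $B$ along the rays from $o$ gives $\av\chi(q,f)\le0$ for all $q\in M$. Let $t=0$, and let $p$ be a maximum point of $q\mapsto\av\chi(q,f)$; it exists because this function equals $-1$ outside a compact set. Then $\av\nabla_p\chi(p,f)=0$, so $\av G=(\av\chi(p,f),0)$. Therefore
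\[
\av\chi(q,f)\le-\epsilon\qquad\text{for all }q\in M .
\]

In both cases put $\cE=\av\rho^2$, computed for the constant centre $(t,p)$. By Proposition \ref{pro:fv}, $W_1(f)\ge2\pi^2\cdot2b\cE$. Set $\xi=(1-b)^2+a^2$.

If $\epsilon>0$, we are in the second case and $\rho=e^u$. Since $1+a^2+b^2=2b+\xi$, Lemma \ref{lem:prod} gives
\begin{equation}\label{eq:gain}
(2b+\xi)\,\cE\ge1+\epsilon\qquad\text{if }\epsilon>0 .
\end{equation}

Next we use a weighted Poincar\'e inequality in the manner of \cite{MoR}. On a nonconstant Fourier mode of $T$, the derivatives $\partial_{v_1},\partial_{v_2},\partial_{v_3}$ act as multiplication by $ik$, $il$, $i(l-k)$, where $(k,l)\in\Z^2\setminus\{0\}$. Since $k^2+l^2+(l-k)^2\ge2$,
\[
\frac12\sum_{i=1}^3\av|\partial_{v_i}G|^2\ge\av|G|^2-|\av G|^2=1-\epsilon^2 .
\]
We have $|\partial_vG|\le\rho|v|$ for all $v$, and $\frac12\sum|v_i|^2=2b+\xi-a$. Hence
\begin{equation}\label{eq:loss}
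(2b+\xi-a)\,\cE\ge1-\epsilon^2 .
\end{equation}

It remains to compare \eqref{eq:gain} and \eqref{eq:loss}. From $0\le1-b\le1-b^2\le a^2\le\frac14$ we get
\[
\xi\le\tfrac54a^2\le\tfrac58a,\qquad 2b\ge\sqrt3,\qquad \frac\xi{2b}<\frac15 .
\]
There are three possibilities.
\begin{itemize}
\item If $\epsilon>\xi/(2b)$, then \eqref{eq:gain} gives $2b\cE>1$.
\item If $\epsilon\le\xi/(2b)$ and $a>0$, then
\[
\epsilon^2\le\frac15\cdot\frac{\xi}{2b}\le\frac{a/8}{2b}<\frac{a-\xi}{2b},
\]
and \eqref{eq:loss} gives $2b\cE>1$.
\item If $\epsilon\le\xi/(2b)$ and $a=0$, then $b=1$ and $\xi=\epsilon=0$, and \eqref{eq:loss} gives $2\cE\ge1$.
\end{itemize}
So $W_1(f)\ge2\pi^2$. Equality can occur only in the last case, with $\cE=\frac12$ and with equality in Proposition \ref{pro:fv}.
\end{proof}

Propositions \ref{pro:long} and \ref{pro:short} prove the inequality in Theorem \ref{thm:main}. To see that it is sharp, fix $p\in M$. In a $3$-dimensional subspace of $T_pM$ take a stereographic image $\Sigma$ of the Clifford torus, and consider $\exp_p(r\Sigma)$. As $r\to0$, the rescaled metrics converge smoothly to the euclidean one. So $\frac14\int|H|^2\,d\mu_g\to2\pi^2$, while the area tends to zero. This completes the proof of Theorem \ref{thm:main}.

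\section{Proof of Theorem \ref{thm:eq} and Theorem \ref{thm:min}}

Assume that $W_1(f)=2\pi^2$. By Propositions \ref{pro:long} and \ref{pro:short}, $T=\R^2/2\pi\Z^2$. Let $t$, $p$ and $G$ be as in Proposition \ref{pro:short}.

\subsection{The equality case for $W_1$}

The map $G$ has mean zero, so the Poincar\'e inequality on the square torus gives
\[
1=\av|G|^2\le\av\big(|G_x|^2+|G_y|^2\big)\le2\av\rho^2=1 .
\]
Equality in the first step means that
\[
G=A_1\cos x+A_2\sin x+A_3\cos y+A_4\sin y
\]
for constant vectors $A_i$. Equality in the second step, together with $|\partial_vG|\le\rho|v|$, means that $G$ is conformal with $|G_x|=|G_y|=\rho$.

Since $\langle G_x,G_y\rangle=0$, the vectors $A_1,A_2$ are orthogonal to $A_3,A_4$. Since $|G_x|$ depends only on $x$ and $|G_y|$ only on $y$, the function $\rho$ is constant, equal to $1/\sqrt2$. So the $A_i$ are mutually orthogonal and of length $1/\sqrt2$. Thus $G$ parametrizes a Clifford torus.

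It follows that $\Phi_p\circ f=\mu_t^{-1}\circ G$ is an embedding onto a M\"obius image of this torus. Its induced metric is $\phi^2\rho^2(dx^2+dy^2)=f^*h$.

Finally, choose a point of the torus with $0<d(p,f)<\pi$, and a nonzero tangent vector there that is orthogonal to the radial direction. If $K^M<1$, Rauch's theorem shows that $d\Phi_p$ strictly shortens this vector, a contradiction. Theorem \ref{thm:eq} is proved.

\subsection{Rigidity for minimal tori}

For a minimal torus $W_1$ is the area, so the inequality in Theorem \ref{thm:min} follows from Theorem \ref{thm:main}. The Clifford torus of a totally geodesic unit $3$-sphere is minimal in $M$ and has area $2\pi^2$. Conversely, assume that $H=0$ and $W_1(f)=2\pi^2$. Then $V^\perp=0$.

We first show that $t=0$. The $\R$-component of $G$ has the form
\[
G^0=\alpha\cos(x-x_0)+\alpha'\cos(y-y_0),\qquad 0\le\alpha,\alpha'\le1/\sqrt2 .
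\]
So $(x_0,y_0+\pi)$ is a critical point of $G^0$ at which $|G^0|<1$. By \eqref{eq:F}, $G^0$ is the image of $\chi(p,f)$ under a diffeomorphism of $[-1,1]$. Hence at this point $\nabla_q\chi$ is nonzero and normal to the torus. As $V^\perp=0$, we conclude that $\sinh t=0$.

Thus $G=\Phi_p\circ f$ and $e^{2u}=\frac12$. By Lemma \ref{lem:chi},
\[
\chi(f(z),f(z'))\le\langle G(z),G(z')\rangle .
\]
The right side has mean zero. By Lemma \ref{lem:prod}, the left side has nonnegative mean. So the two sides agree for all $z,z'$.

Let $\R^4\subset\R\oplus T_pM$ be the span of the $A_i$, and let $N\subset\R^4$ be the cone over $G(T)$. We have just shown that
\[
\iota:N\to Y_0,\qquad \iota(rG(z))=(r,f(z)),
\]
preserves distances. By the Kirszbraun theorem of Lang and Schroeder \cite{LS}, a $1$-Lipschitz map from a subset of a euclidean space to a complete CAT(0) space has a $1$-Lipschitz extension to the whole space. We extend $\iota$ to $\R^4$ in this way.

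By Lemma \ref{lem:chi}, the map $\hat\Phi(r,q)=r\Phi_p(q)$ is $1$-Lipschitz from $Y_0$ to $\R\oplus T_pM$. The composition $\hat\Phi\circ\iota$ is therefore $1$-Lipschitz, and it fixes $N$ pointwise. The fixed point set of a $1$-Lipschitz map between euclidean spaces is convex, and the convex hull of $N$ is $\R^4$. So $\hat\Phi\circ\iota$ is the identity on $\R^4$, and $\iota$ preserves distances on all of $\R^4$.

Since $\iota(0)=o$, the map $\iota$ restricts to a distance preserving map $\Sp^3\to(M,\delta)$. This map sends great circles to geodesics and preserves the angles between them. In normal coordinates it is therefore a linear isometry, so it is a smooth totally geodesic embedding. By construction $f=\iota\circ G$. If $n=3$, the image of $\Sp^3$ is open and closed in $M$, so $M$ is the unit sphere. Theorem \ref{thm:min} is proved.

\end{document}
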